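\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bU}{{\bf U}}
\newcommand{\bR}{{\bf R}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}
\newcommand{\pf}{\smallskip\noindent{\bf Proof\hspace{1em}}}
\newcommand{\epf}{\hfill$\Box$\medskip}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{notation}[equation]{Notation}
\newtheorem{hypo}[equation]{Hypothesis}
\newtheorem{ddef}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
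\newtheorem{summ}[equation]{}

\begin{document}

\title{Uniform bounds for the Brauer characters\\
of finite groups of Lie type\\
in non-describing characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $c>0$ such that
$|\varphi(g)|\le\varphi(1)^{1-c\log|g^G|/\log|G|}$ for every finite
quasisimple group $G$ of Lie type, every non-describing prime $\ell$,
every irreducible $\ell$-Brauer character $\varphi$ of $G$ and every
$\ell$-regular element $g$. This extends the uniform character bound of
Larsen and Tiep from ordinary to modular representations. We give
applications to Harish-Chandra restriction and to tensor powers of
irreducible modules.
\end{abstract}

\section*{Introduction}

Let $G$ be a finite group of Lie type in characteristic $p$ and let
$\ell\ne p$ be a prime. For the general linear groups Dipper and James
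\cite{dija} expressed the $\ell$-decomposition matrices, and with them
the irreducible Brauer characters, in terms of $q$-Schur algebras.
Gruber and Hiss \cite{grhi} did the same for classical groups at linear
primes. Dipper and Gruber \cite{digr} carried the method over to general
groups of Lie type. There it reaches only some of the irreducible
modules, and they expected the others to require different ideas. Much
has been learnt since. The unipotent decomposition matrices are
unitriangular under mild conditions \cite{bdt}, and only finitely many
of them occur for a given type \cite{et2}. But the irreducible Brauer
characters are still unknown, even for unitary and symplectic groups,
and these results give no bound for their values which is uniform in the
rank.

For ordinary characters such bounds have been studied intensively.
Gluck \cite{gl} bounded $|\chi(g)|/\chi(1)$ in terms of the size of the
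field. Bounds of the form $|\chi(g)|\le C\chi(1)^\alpha$ with $\alpha<1$
were obtained for various classes of elements in \cite{blst,glt1,glt2}.
Finally Larsen and Tiep \cite{lati} found an estimate of this kind which
covers all groups, characters and elements, and which is optimal up to
the value of one constant. Far less is known for Brauer characters.
Gluck and Magaard \cite{glma} estimated character ratios and fixed point
spaces. For general and special linear groups \cite{blst} contains
exponential bounds, with a factor depending on the rank.

In this paper we prove the full analogue of the theorem of Larsen and
Tiep. There is an absolute constant $c>0$ such that
$$
|\varphi(g)|\ \le\ \varphi(1)^{\,1-c\,\frac{\log|g^G|}{\log|G|}}
$$
for all quasisimple $G$, all irreducible $\ell$-Brauer characters
$\varphi$ and all $\ell$-regular $g\in G$ (Theorem \ref{main}). Nothing
is assumed about the type, the field, the block or the prime $\ell\ne p$.
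It follows for instance that, for simple $G$, a tensor power of a
nontrivial irreducible module involves all irreducible modules as soon
as its dimension exceeds a fixed power of $|G|$.

The methods used for ordinary characters do not transfer. The
orthogonality relations no longer give the bound $|C_G(g)|^{1/2}$. The
formula for the mean value of a character on a product of conjugacy
classes, on which \cite{lati} rests, is lost as well. To write $\varphi$
in terms of ordinary characters one would have to invert an unknown
decomposition matrix of unbounded size. We work instead with subgroups
of order prime to $\ell$, on which $\varphi$ is an ordinary character.
The results of \cite{glt1,glt2,lati} are not used, so that for $\ell=0$
we obtain a new and short proof of the bound of Larsen and Tiep.

We should say what is not achieved. We do not determine the
decomposition matrices, and our estimates do not identify any particular
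Brauer character. Also the constant $c$ which comes out of the proof is
very small.

The paper is arranged as follows. Section one contains some elementary
inequalities and a bound for Brauer characters at regular semisimple
elements. The latter is derived from the projective modules constructed
by Eteve \cite{et1} and Zhu \cite{zhu}.

In section two we introduce our main tool, the matrix subgroups of a
classical group, and show that the mean square of $\varphi/\varphi(1)$
on a large matrix subgroup is bounded by a negative power of
$\varphi(1)$. To measure a representation by the ranks of the characters
of such a subgroup is an idea of Howe, developed for finite groups in
\cite{guho} and \cite{glt2}. We combine it with a quantitative form of
the exchange of root subgroups familiar from automorphic forms
\cite{grs}.

In section three we prove the bound for classical groups of large
dimension. Elements with a large invariant singular subspace are moved
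into matrix subgroups by taking commutators. For the others we apply the
result of section one to a tensor power of the module.

Section four treats the groups of bounded rank and contains the main
theorem and its applications.

\section{Preliminaries}

Throughout $p$ is a prime and $k$ is an algebraically closed field of
characteristic $\ell\ne p$. We allow $\ell=0$, in which case Brauer
characters are ordinary characters and all elements are $\ell$-regular.
Modules are finite dimensional left modules. If a group $A$ acts on $V$,
then $V^A$ is the space of fixed points and $V_\zeta$ is the eigenspace
for a linear character $\zeta$ of $A$. We write $\Av$ for the average
over a finite set, and $[x,y]=xyx^{-1}y^{-1}$.

On a subgroup of order prime to $\ell$ every Brauer character is an
ordinary character. This applies to $R\langle g\rangle$ whenever $R$ is
a $p$-subgroup normalized by an $\ell$-regular element $g$.

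\begin{lemma}\label{comm}
Let $\varphi$ be a Brauer character of a finite group, let $K$ be a
subgroup of order prime to $\ell$, and let $A\le K$ and $g\in K$. Then
$$
\Big|\frac{\varphi(g)}{\varphi(1)}\Big|^2\le
\Av_{x\in A}\frac{\varphi([x,g])}{\varphi(1)}.
$$
\end{lemma}

\pf Let $\rho$ be a unitary representation of $K$ affording $\varphi$
and put $P=\Av_{x\in A}\rho(xgx^{-1})$. Then $\tr P=\varphi(g)$ and
$\tr PP^*=\Av_x\varphi([x,g])$. By the Cauchy-Schwarz inequality
$|\tr P|^2\le\varphi(1)\tr PP^*$. \epf

\begin{notation}\label{mu}{\rm
Let $G$ be a finite group, $V$ a nonzero $kG$-module with Brauer
character $\varphi$, and $A$ a $p$-subgroup of $G$. We put
$$
\mu_V(A)=\Av_{u\in A}\Big|\frac{\varphi(u)}{\varphi(1)}\Big|^2
=\frac{\dim(V\otimes V^*)^A}{\dim V\otimes V^*}.
$$
Thus $\mu_V(A')\le\mu_V(A)\le1$ if $A\le A'$. If $A$ is abelian, then
$\mu_V(A)=\sum_\zeta(\dim V_\zeta/\dim V)^2$.}
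\end{notation}

\begin{lemma}\label{mubounds}
Let $D=\dim V$.
\begin{enumerate}
\item For every linear character $\zeta$ of $A$ we have
$\dim(V\otimes V^*)_\zeta\le\mu_V(A)D^2$.
\item If $V$ is irreducible, then
$\mu_V(A)\le|A\backslash G/A|^{1/2}/D$.
\item If $V$ is a composition factor of the reduction modulo $\ell$ of
an ordinary character $\Psi$, then
$\mu_V(A)\le D^{-2}\Av_{u\in A}|\Psi(u)|^2$.
\end{enumerate}
\end{lemma}

\pf Part (i) holds because the character of $V\otimes V^*$ is
nonnegative on $A$. Let $m_\theta$ be the multiplicity in $V$ of the
irreducible $kA$-module $\theta$, so that
$\mu_V(A)=D^{-2}\sum m_\theta^2$. Then (iii) is clear. If $V$ is
irreducible, its projective cover occurs $m_\theta$ times as a summand
of the projective module $\Ind_A^G\theta$. The endomorphism ring of the
latter therefore has dimension at least $m_\theta^2$, and by Mackey's
formula at most $\theta(1)^2|A\backslash G/A|$. Now (ii) follows from
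$\sum m_\theta\theta(1)=D$. \epf

We turn to regular semisimple elements.

\begin{summ}\label{tilt}{\rm
Let $\bH$ be a connected reductive group over $\bar\F_p$ with a
Steinberg endomorphism $F$, and let $H=\bH^F$. Let $W$ be the Weyl group
of an $F$-stable maximal torus $\bT_0$ in an $F$-stable Borel subgroup,
and let $l$ be its length function. For $w\in W$ and a linear character
$\theta$ of $T_w=\bT_0^{wF}$ we have the Deligne-Lusztig character
$R_w(\theta)$. If $\theta$ has order prime to $\ell$ we put
$$
\hat R_w(\theta)=\sum_\eta R_w(\theta\eta),
$$
where $\eta$ runs through the characters of $T_w$ of $\ell$-power order.
This generalized character vanishes on the $\ell$-singular elements.

We need the free monodromic Hecke category of $\bH$ with coefficients in
$\bar\F_\ell$. It is a triangulated category with a convolution product.
It has standard and costandard objects $\Delta_{w,\theta}$ and
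$\nabla_{w,\theta}$, where $w\in W$ and $\theta$ is a character of the
tame fundamental group of $\bT_0$ of finite order prime to $\ell$. The
characters of $T_w$ of order prime to $\ell$ are among these. An object
is \emph{tilting} if it has both a filtration by standard objects and a
filtration by costandard objects. In convolutions we suppress the
characters, which are always chosen to match. The following facts are
found in \cite[\S\S1.2, 2.2, 2.3]{et1} and \cite[\S2.1]{et3}. The last
one is the main theorem of \cite{et1}, obtained independently in
\cite{zhu}.
\begin{enumerate}
\item The objects $\Delta_1=\nabla_1$ are units. If $l(xy)=l(x)+l(y)$,
then $\Delta_x*\Delta_y\cong\Delta_{xy}$ and
$\nabla_x*\nabla_y\cong\nabla_{xy}$. For a simple reflection $t$ the
objects $\Delta_t$ and $\nabla_t$ are inverse to each other.
\item For a simple reflection $t$ either
$\Delta_{t,\theta}\cong\nabla_{t,\theta}$, or there is an object
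$\Xi_{t,\theta}$ with triangles
$\Delta_{t,\theta}\to\Xi_{t,\theta}\to\Delta_{1,\theta}$ and
$\Delta_{1,\theta}\to\Xi_{t,\theta}\to\nabla_{t,\theta}$.
\item There is a triangulated functor $\ch$ to the derived category of
$\bar\F_\ell H$-modules such that $\ch\Delta_{w,\theta}$ has Brauer
character $(-1)^{l(w)}\hat R_w(\theta)$ if $\theta$ is a character of
$T_w$.
\item This functor takes tilting objects to projective modules in
degree zero.
\end{enumerate}}
\end{summ}

\begin{lemma}\label{proj}
Let $\ell>0$. Then $\hat R_w(\theta)$ is a sum of at most $2^{l(w)}$
terms $\pm\Phi$, where each $\Phi$ is the character of a projective
module and is itself a sum of at most $2^{l(w)}$ terms
$\pm\hat R_x(\theta')$.
\end{lemma}

\pf Let $w=t_1\cdots t_m$ be reduced, so that
$\Delta_{w,\theta}=\Delta_{t_1}*\cdots*\Delta_{t_m}$. Put
$\Xi_i=\Delta_{t_i}$ in the first case of \ref{tilt}(ii) and
$\Xi_i=\Xi_{t_i}$ in the second. In the Grothendieck group
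$[\Delta_{t_i}]$ equals $[\Xi_i]$ or $[\Xi_i]-[\Delta_1]$. Hence
$[\Delta_{w,\theta}]$ is a signed sum of at most $2^m$ convolutions of
some of the $\Xi_i$.

Now $\Delta_x*\Xi_i$ is either $\Delta_{xt_i}$ or has a filtration with
factors $\Delta_{xt_i}$ and $\Delta_x$. To see this use the first
triangle if $xt_i>x$ and the second if $xt_i<x$. The same holds for
costandard objects. So each of our convolutions is tilting and has at
most $2^m$ standard factors. These have the same left and right
monodromy as $\Delta_{w,\theta}$, so \ref{tilt}(iii) applies to them.
The lemma follows by applying $\ch$. \epf

\begin{thm}\label{regular}
Let $s\in H$ be an $\ell$-regular semisimple element whose connected
centralizer is a maximal torus $\bT$ of type $w$. Then
$$
|\varphi(s)|\le4^{l(w)}|W|^3
$$
for every irreducible Brauer character $\varphi$ of $H$.
\end{thm}

\pf By \cite[6.3, 6.8]{dl} an ordinary irreducible character $\chi$
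occurs in $R_x(\theta)$ for at most $|W|$ characters $\theta$ of $T_x$,
with multiplicities of absolute value at most $|W|^{1/2}$. By
\cite[7.6]{dl} every class function $f$ satisfies
$f(s)=\sum_\theta\theta(s)\langle f,R_w(\theta)\rangle$. This settles
the case $\ell=0$.

For $\ell>0$ we extend $\varphi$ by zero and obtain
$$
\varphi(s)=\sum_\theta\theta(s)\,\langle\varphi,\hat R_w(\theta)\rangle,
$$
where $\theta$ now has order prime to $\ell$. By \cite{brmi} the block
of $\varphi$ determines the geometric conjugacy class of any $\theta$
which contributes. So there are at most $|W|$ nonzero terms. Choose
$\chi$ whose reduction contains $\varphi$. For $\Phi$ as in Lemma
\ref{proj} the number $\langle\varphi,\Phi\rangle$ is the multiplicity
of the projective cover of $\varphi$ in $\Phi$. Hence
$$
0\le\langle\varphi,\Phi\rangle\le\langle\chi,\Phi\rangle
\le2^{l(w)}|W|^{3/2},
$$
and the theorem follows. \epf

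\begin{cor}\label{regcor}
Keep this notation and let $H_0=[\bH,\bH]^F$. Let
$K=H_0\langle g\rangle$ be a finite group in which $H_0$ is normal,
where $g$ is $\ell$-regular and induces the same automorphism of $H_0$
as $s$. Then $|\psi(g)|\le4^{l(w)}|W|^3$ for every irreducible Brauer
character $\psi$ of $K$.
\end{cor}

\pf Since $K/H_0$ is generated by $g$, Clifford theory gives
$\psi(g)=0$ unless $\psi$ is irreducible on $H_0$. In that case the
restriction extends to a Brauer character $\psi'$ of
$H_0\langle s\rangle$. By Schur's lemma $g$ and $s$ act by proportional
operators, so $|\psi(g)|=|\psi'(s)|$. The group $H_0\langle s\rangle$ is
normal in $H=H_0\bT^F$, and $\bT^F$ centralizes $s$. So if $\varphi$ is
an irreducible Brauer character of $H$ lying over $\psi'$, then
$\varphi(s)$ is a positive integral multiple of $\psi'(s)$. \epf

\section{Matrix subgroups of classical groups}

\begin{summ}\label{class}{\rm
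In this section and the next $G=\bG^F$ is one of the simply connected
groups $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$ and $Spin^\epsilon_n(q)$. In the
last case $n$ is even if $q$ is even. Let $E$ be the natural module. It
has dimension $n$ over a field $\F$ with $Q$ elements, where $Q=q^2$ for
unitary groups and $Q=q$ otherwise. The kernel of $G$ on $E$ is central
of order prime to $p$, and we identify $p$-subgroups of $G$ with their
images in $GL(E)$.

We speak of the \emph{linear case} if $G=SL_n(q)$ and of the
\emph{form case} otherwise. In the form case a subspace is called
\emph{singular} if it is totally singular, and $s^*$ is the adjoint of
an endomorphism $s$ of $E$. In the linear case every subspace counts as
singular. Let $\nu$ be the largest dimension of a singular subspace.
Thus $\nu=n$ or $n/2-1\le\nu\le n/2$.

The \emph{support} $\supp(g)$ of $g\in G$ is the least rank of
$g-\lambda$ on $E\otimes\bar\F$, for $\lambda\in\bar\F$. It is zero only
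if $g$ is central. We shall often use that at most $Q^{2ar}$ square
matrices of size $a$ over $\F$ have rank at most $r$.}
\end{summ}

\begin{hypo}\label{hyp}
$V$ is a nontrivial irreducible $kG$-module with Brauer character
$\varphi$ and dimension $D=Q^{n\tau}$, and $n$ is sufficiently large.
\end{hypo}

This is assumed until the end of section three, and we write $\mu$ for
$\mu_V$. The lower bounds on $n$ and the positive constants
$c_1,c_2,\ldots$ never depend on $G$, $\ell$ or $V$. By \cite{lase} and
since $D\le|G|$, the real number $\tau$ satisfies $1/3\le\tau\le n$. In
particular $D\ge2^{n/3}$, so constant factors can be absorbed into
arbitrarily small powers of $D$.

\begin{ddef}\label{frame}{\rm
Let $a\ge1$ and $b\ge2$ be integers with $ab\le\nu$. Let ${\cal I}$ be
$\{1,\ldots,b\}$ in the linear case and $\{\pm1,\ldots,\pm b\}$ in the
form case. A \emph{frame} of type $(a,b)$ is a decomposition
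$$
E=E_0\oplus\bigoplus_{i\in{\cal I}}E_i
$$
with $\dim E_i=a$ for $i\in{\cal I}$. In the form case we require that
these $E_i$ are singular and that $E_i\perp E_j$ unless $j=-i$. We
regard $s\in\Hom(E_j,E_i)$ as an endomorphism of $E$ which vanishes on
the other summands. For $i\ne j$ in ${\cal I}$ we put
$$
x_{ij}(s)=1+s\quad\text{(linear case)},\qquad
x_{ij}(s)=1+s-s^*\quad\text{(form case)}.
$$
Then $x_{ij}$ is a homomorphism from $\Hom(E_j,E_i)$ onto an abelian
$p$-subgroup $X_{ij}$ of $G$. It is injective if $j\ne-i$. A group of
the form $X_{12}$ is called a \emph{matrix subgroup of size $a$}.}
\end{ddef}

In the form case $X_{ij}=X_{-j,-i}$. Multiplying out one finds
\begin{equation}\label{rel}
[x_{ij}(s),x_{jh}(t)]=x_{ih}(st)\qquad
\text{if }i\ne h\text{ and }j\notin\{\pm i,\pm h\},
\end{equation}
and in this situation $X_{ih}$ commutes with $X_{ij}$ and $X_{jh}$. The
case $h=-i$ is included.

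Fix a nontrivial additive character $\omega$ of $\F$. Every linear
character $\zeta$ of $X_{ih}$ is given by
$x_{ih}(s)\mapsto\omega(\tr zs)$ for a unique $z\in\Hom(E_i,E_h)$. We
put $\rk\zeta=\rk z$.

\begin{lemma}\label{step}
Let $i,j,h$ be as in {\rm(\ref{rel})}. Let $A$ be a $p$-subgroup of $G$
which contains $X_{ij}$ or $X_{jh}$ and is normalized by $Z=X_{ih}$.
Then
$$
\mu(A)\le2\,\mu(AZ)^{1/3}.
$$
\end{lemma}

\pf Suppose that $X_{ij}\le A$; the other case is symmetric. Let
$M=V\otimes V^*$. Then $M^A$ is the direct sum of the spaces
$M^A\cap M_\zeta$, where $\zeta$ runs through the linear characters of
$Z$. We estimate these in two ways.

First, $AZ$ acts on $M^A\cap M_\zeta$ by a linear character. By Lemma
\ref{mubounds}(i) its dimension is at most $\mu(AZ)\dim M$.

Secondly, let $\zeta$ correspond to $z$. By (\ref{rel}) the element
$x_{jh}(t)$ maps the fixed space of $X_{ij}$ in $M_\zeta$ onto the
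eigenspace of $X_{ij}$ in $M_\zeta$ corresponding to $tz$. As $t$
varies, $tz$ takes $Q^{a\rk\zeta}$ values. Hence
$\dim(M^A\cap M_\zeta)\le Q^{-a\rk\zeta}\dim M_\zeta$.

Let $r\ge0$ be an integer. We use the first estimate if $\rk\zeta\le r$
and the second otherwise, and get
$$
\mu(A)\le Q^{2ar}\mu(AZ)+Q^{-a(r+1)}.
$$
Now choose $r$ with $Q^{-3a(r+1)}<\mu(AZ)\le Q^{-3ar}$. \epf

For $1\le i\le b$ let $R_i$ be the group generated by the $X_{ij}$ with
$j\ne i$ and $|j|\ge i$. The usual commutator relations show that $R_i$
is normalized by $R_j$ for $j>i$. Moreover $R_i$ is abelian in the
linear case, and its derived group lies in $X_{i,-i}$ in the form case.
We call $U_b=R_1R_2\cdots R_b$ the \emph{triangular group} of the frame.

\begin{cor}\label{chain}
If $b\ge3$, then $\mu(X_{12})\le4\,\mu(U_b)^{\varepsilon}$, where
$\varepsilon=3^{-4b^2}$.
\end{cor}

\pf We build up $U_b$ from $X_{12}$ by adjoining one group $X_{ih}$ at a
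time. Negative indices are to be ignored in the linear case. First we
adjoin $X_{1,-1}$ and then the $X_{1h}$ with $|h|\ge3$, using Lemma
\ref{step} with $j=2$. Next we adjoin $X_{1,-2}$, using $j=3$. This
gives $R_1$. For $i=2,\ldots,b$ in turn we then adjoin the groups
$X_{ih}$ which generate $R_i$, beginning with $X_{i,-i}$. Here Lemma
\ref{step} applies with $j=1$, since $X_{1h}\le R_1$. In each step the
new group normalizes the group already constructed. There are at most
$4b^2$ steps, and $2^{1+1/3+1/9+\cdots}<4$. \epf

So we need an upper bound for $\mu(U_b)$. For large modules it will come
from Lemma \ref{mubounds}(ii). For small modules we look for a small
ordinary character containing $\varphi$. The argument iterates the
restriction to a point stabilizer used in \cite{lase} and \cite{gmst}.
The result is a crude modular substitute for the character level of
\cite{glt1}.

\begin{thm}\label{lift}
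Suppose that $\tau\le n/40$. Then there are an integer $J\le60\tau$ and
an ordinary character $\Psi$ of $G$, whose reduction contains $\varphi$,
such that $|\Psi(u)|\le|E^u|^J$ for all $p$-elements $u\in G$.
\end{thm}

\pf Put $G_0=G$, unless $G$ is symplectic and $q$ is even, in which case
we take $G_0=\Omega_n^+(q)\le G$. Choose subgroups
$G_0\ge G_1\ge\cdots$ of the same kind as $G_0$, where $G_t$ has degree
$n-4t$ and is embedded in the standard way. In the form case $G_{t+1}$
is the pointwise stabilizer in $G_t$ of two orthogonal hyperbolic
planes.

Let $m=n-4t\ge n/2$ and let $Y$ be a nontrivial irreducible
$kG_t$-module. We claim that $Y$ has a $kG_{t+1}$-submodule
$\Omega\otimes Y'$ with the following properties. The module $Y'$ is
irreducible with $\dim Y'\le Q^{-n/5}\dim Y$, and $\Omega$ is the
reduction of an ordinary representation whose character is bounded by
$|E^u|$ at every $p$-element $u$.

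Let $R$ be the unipotent radical of the stabilizer in $G_t$ of a
singular point. Let $G'\ge G_{t+1}$ be the derived group of a Levi
complement and $E'$ its natural module, of dimension $m-1$ or $m-2$. The
linear characters of $R$ correspond to the vectors of $E'$. Since $G_t$
is quasisimple, $R$ acts nontrivially on $Y$.

Suppose that a nontrivial linear character $\zeta$ of $R$ occurs in $Y$.
Its $G'$-orbit has at least $Q^{m-4}$ elements. The orbit contains a
character fixed by $G_{t+1}$, because $G'$ is transitive on the nonzero
vectors of a given norm and a hyperbolic plane represents every norm.
With this choice of $\zeta$ we take $\Omega=k$ and $Y'\le Y_\zeta$.

Otherwise $R$ is nonabelian, so $G_t$ is unitary, or symplectic with $q$
odd, and a nontrivial character $\zeta$ of $Z(R)$ occurs in $Y$. There
is a unique irreducible representation $\Omega$ of $R$ over $\zeta$. It
has degree $|E'|^{1/2}$ and extends to the Weil representation of $RG'$,
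whose character at $u\in G'$ has absolute value $|E'^u|^{1/2}$, see
\cite{ge}. Hence $Y_\zeta\cong\Omega\otimes Y''$ for some $kG'$-module
$Y''$, and we take $Y'\le Y''$. This proves the claim.

We apply the claim repeatedly, starting from an irreducible
$kG_0$-submodule of $V$. After $t\le5\tau\le n/8$ steps we arrive at the
trivial module. So $V$ has a $kG_t$-submodule
$\Omega_1\otimes\cdots\otimes\Omega_t$ and is a factor module of the
corresponding induced module. Let $\Psi$ be the ordinary induced
character. Then $|\Psi(u)|$ is at most $|E^u|^t$ times the number of
fixed points of $u$ on $G/G_t$.

If $G_0=G$, then $G/G_t$ is an orbit of $G$ on tuples of at most $8t$
vectors and linear forms. So $u$ has at most $|E^u|^{8t}$ fixed points.
If $G_0\ne G$, then $G/G_t$ is a double cover of an orbit on tuples
consisting of $4t$ vectors and a quadratic form polarizing to the given
symplectic form. At most $|E^u|$ such forms are fixed by $u$, and
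$|E^u|\ge2$. In all cases we may take $J=9t+2\le60\tau$. \epf

\begin{lemma}\label{triang}
Let $b\ge3$ and let $n$ be large in terms of $b$. Let $U_b$ be the
triangular group of a frame of type $(a,b)$ with
$a=\lfloor\nu/b\rfloor$.
\begin{enumerate}
\item We have $|U_b\backslash G/U_b|\le Q^{4n^2/b}$.
\item For every integer $J\ge1$ we have
$\Av_{u\in U_b}|E^u|^{2J}\le Q^{4Jn/b+16bJ^2}$.
\end{enumerate}
\end{lemma}

\pf Let $U$ be a Sylow $p$-subgroup containing $U_b$. In the linear case
$|U|\le Q^{n^2/2}$ and $|U_b|=Q^{a^2b(b-1)/2}$. In the form case
$|U|\le Q^{n^2/4}$ and $|U_b|\ge Q^{a^2b(b-1)}$. As $ab>\nu-b$, we get
$|U:U_b|\le Q^{n^2/b}$ for large $n$. The Bruhat decomposition gives
$|U\backslash G/U|\le Q^n2^nn!\le Q^{2n^2/b}$, and (i) follows.

For $u\in U_b$ and $1\le i<b$ let $s_i\in\Hom(E_{i+1},E_i)$ be the
corresponding component of $u-1$. The map $u\mapsto(s_i)_i$ is a
surjective homomorphism, so the $s_i$ are independent and uniformly
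distributed. The matrix of $u-1$ is strictly block triangular. The
$s_i$, and in the form case also the $-s_i^*$, lie on its first
superdiagonal. Hence $\rk(u-1)$ is at least $\sum\rk s_i$ in the linear
case and at least $2\sum\rk s_i$ in the form case. For large $n$ it
follows that
$$
\dim E^u\le2n/b+2\sum_i\dim\ker s_i.
$$
For a random square matrix $s$ of size $a$, the average of
$|\ker s|^e$ is the sum of $Q^{-a\dim\langle v_1,\ldots,v_e\rangle}$
over all $v_1,\ldots,v_e\in\F^a$. The tuples with a given space of
linear relations contribute at most $1$. So this average is at most the
number of subspaces of $\F^e$, which is at most $Q^{e^2}$. Taking $e=4J$
we obtain (ii). \epf

\begin{thm}\label{key}
There is $c_1>0$ such that $\mu(N)\le D^{-c_1}$ for every matrix
subgroup $N$ of size $\lfloor n/100\rfloor$.
\end{thm}

\pf Let $\delta=(480\cdot115200)^{-1}$. Put $b=480$ if $\tau\le\delta n$
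and $b=4/\delta$ otherwise. The group $N$ contains the group $X_{12}$ of
a frame of type $(\lfloor\nu/b\rfloor,b)$. By Corollary \ref{chain} it
suffices to show that $\mu(U_b)\le D^{-1/2}$.

Let $\tau\le\delta n$ and take $J$ from Theorem \ref{lift}. Then
$$
4Jn/b+16bJ^2\le n\tau/2+57600\,b\tau^2\le n\tau.
$$
Lemmas \ref{mubounds}(iii) and \ref{triang}(ii) give
$\mu(U_b)\le D^{-1}$.

If $\tau>\delta n$, then $Q^{4n^2/b}\le D$. Lemmas \ref{mubounds}(ii)
and \ref{triang}(i) give $\mu(U_b)\le D^{-1/2}$. \epf

\section{Brauer characters of classical groups}

We keep Hypothesis \ref{hyp}, and $g$ denotes an $\ell$-regular element
of $G$. For $c>0$ we say that $g$ is \emph{$c$-bounded} if
$$
|\varphi(g)|/D\le D^{-c\supp(g)/n}.
$$
Since $\supp(g)\le n$, this holds whenever $|\varphi(g)|/D\le D^{-c}$.

\begin{thm}\label{small}
There is $c_2>0$ such that every $g$ with $\supp(g)\le n/10$ is
$c_2$-bounded.
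\end{thm}

\pf Let $d=\supp(g)=\rk(g-\lambda)$. The eigenvalue $\lambda$ is unique
and therefore lies in $\F$. There is a frame of type
$(\lfloor n/100\rfloor,2)$ such that $g$ stabilizes $E_0$ and acts as
$\lambda$ on the other summands. Indeed, in the form case the eigenspace
contains a nondegenerate subspace of dimension at least $n-2d$. In the
linear case it contains a subspace of this dimension which meets
$(g-\lambda)E$ trivially, and we choose $E_0\supseteq(g-\lambda)E$. Put
$N=X_{12}$.

In the linear case let $X=1+\Hom(E_0,E_1)$ and $Y=1+\Hom(E_2,E_0)$. In
the form case let $X$ be the unipotent radical of the stabilizer of
$E_1$ in the classical group of $E_1\oplus E_0\oplus E_{-1}$, and let
$Y$ be that of the stabilizer of $E_{-2}$ in the classical group of
$E_{-2}\oplus E_0\oplus E_2$. Taking components of $x-1$ and $y-1$ we
obtain surjective homomorphisms
$$
\pi_1:X\to\Hom(E_0,E_1),\qquad\pi_2:Y\to\Hom(E_2,E_0),
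$$
and $[x,y]=x_{12}(\pi_1(x)\pi_2(y))$. The element $g$ normalizes $X$,
$Y$ and the $p$-group $XYN$. For $x\in X$ we have
$\pi_1([x,g])=\pi_1(x)\gamma$, where $\gamma$ is the restriction of
$1-\lambda g^{-1}$ to $E_0$. It has rank $d$.

We apply Lemma \ref{comm} first to $X$ and $g$, and then to $Y$ and
$[x,g]$. With the Cauchy-Schwarz inequality this gives
$$
\Big|\frac{\varphi(g)}D\Big|^4
\le\Av_{x\in X}\Big|\frac{\varphi([x,g])}D\Big|^2
\le\Av_{s,t}\frac{\varphi(x_{12}(-s\gamma t))}D,
$$
where $s\in\Hom(E_0,E_1)$ and $t\in\Hom(E_2,E_0)$. Let the character
$\zeta$ of $N$ correspond to $z$. The average of $\omega(-\tr zs\gamma t)$
over $s$ and $t$ is the proportion of those $s$ with $zs\gamma=0$, which
is $Q^{-d\rk\zeta}$. Writing $v_\zeta=\dim V_\zeta/D$ and using the
concavity of $y\mapsto y^{d/n}$ we get
$$
\Big|\frac{\varphi(g)}D\Big|^4\le\sum_\zeta v_\zeta Q^{-d\rk\zeta}
\le\Big(\sum_\zeta v_\zeta Q^{-n\rk\zeta}\Big)^{d/n}.
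$$
Now $\sum v_\zeta^2=\mu(N)$ and $\sum Q^{-2n\rk\zeta}\le2$. So by
Theorem \ref{key} the sum in brackets is at most
$(2D^{-c_1})^{1/2}\le D^{-c_1/4}$. We may take $c_2=c_1/16$. \epf

\begin{lemma}\label{normal}
For $\beta,c>0$ there is $c'>0$ such that the following holds for large
$n$. Suppose that $g$ normalizes a $p$-subgroup $R$ consisting of
$c$-bounded elements, and that $|R:C_R(g)|\ge Q^{\beta n^2}$. Then $g$
is $c'$-bounded.
\end{lemma}

\pf As $x$ runs through $R$, the commutator $[x,g]$ is uniformly
distributed on a subset of $R$ with $|R:C_R(g)|$ elements. At most
$Q^{\beta n^2/2}$ of these have support at most $\beta n/4$. By Lemma
\ref{comm}
$$
|\varphi(g)/D|^2\le Q^{-\beta n^2/2}+D^{-c\beta/4}
\le D^{-\beta/2}+D^{-c\beta/4},
$$
which implies the assertion. \epf

\begin{cor}\label{unip}
There is $c_3>0$ such that $g$ is $c_3$-bounded whenever it stabilizes a
singular subspace $I$ with $n/200\le\dim I\le n/100$. In particular all
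$p$-elements of $G$ are $c_3$-bounded.
\end{cor}

\pf We may assume that $\supp(g)>n/10$. Let $R$ be the unipotent radical
of the stabilizer of $I$. Its elements have support at most $2\dim I$,
so they are $c_2$-bounded. Put $E'=E/I$ in the linear case and
$E'=I^\perp/I$ in the form case. Then $R$ maps $g$-equivariantly onto
$\Hom(E',I)$. For every $\lambda\in\bar\F$ the rank of $g-\lambda$ on
$E'$ is at least $n/10-2\dim I\ge n/20$. Triangularizing $g$ on
$I\otimes\bar\F$ we see that $g-1$ has rank at least $(n/20)\dim I$ on
$\Hom(E',I)$. So Lemma \ref{normal} applies with $\beta=1/4000$.

A $p$-element lies in a Borel subgroup and hence stabilizes a singular
subspace of the required dimension. \epf

\begin{notation}\label{regpart}{\rm
Write $E=\bigoplus_fE(f)$ for the primary decomposition with respect to
$g$, where $f$ runs through the monic irreducible polynomials over $\F$.
The \emph{regular part} $E_g$ is the sum of those $E(f)$ with
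$f\ne x\pm1$ on which $g$ acts irreducibly and which, in the form case,
are nondegenerate. We write $g=g_sg_u$ for the Jordan decomposition.}
\end{notation}

\begin{lemma}\label{nonreg}
There is $c_4>0$ such that $g$ is $c_4$-bounded whenever
$\dim E_g<n/200$.
\end{lemma}

\pf We first show that $g$ stabilizes a singular subspace $I$ with
$\dim I>n/100$. In the linear case take $I=E$. In the form case we use
the description of the centralizer of $g_s$ in \cite[IV.2]{spst}. A
degenerate component $E(f)$ is singular and is paired with another
component, and we take one of the two. A nondegenerate component with
$f\ne x\pm1$ is a hermitian space, of dimension $e$ say, over the field
$\F[x]/(f)$. Here $g_s$ acts as a scalar and $g_u$ as a unitary
transformation. So $g$ stabilizes a singular subspace of dimension
$\lfloor e/2\rfloor$ over this field. This is at least $e/3$ unless
$E(f)\subseteq E_g$. If $f=x\pm1$, then $g$ stabilizes a singular
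subspace of $E(f)$ of dimension at least $\frac12\dim E(f)-1$, because
in a nondegenerate space of dimension at least three the number of
singular points is prime to $p$. The sum $I$ of all these subspaces has
dimension at least $(n-\dim E_g)/3-2$.

Consider a composition series of $I$ for $\langle g\rangle$. By
Corollary \ref{unip} we may assume that none of its terms has dimension
between $n/200$ and $n/100$. Then it has a factor $S=I_1/I_0$ of
dimension $d>n/200$.

In the linear case $S$ occurs at least twice in $E$, since
$\dim E_g<d$. So there is a $g$-stable subspace $I'$ such that $S$
occurs in both $I'$ and $E/I'$. The group $R=1+\Hom(E/I',I')$ has
$\Hom(S,S)$ as a $g$-equivariant subquotient. By Schur's lemma
$|R:C_R(g)|\ge Q^{d^2-d}$.

In the form case let $R$ be the group of $p$-elements $u\in G$ with
$(u-1)E\subseteq I_1$. Then $u\mapsto u-1$ induces a $g$-equivariant
homomorphism from $R$ to $\Hom(I_0^\perp/I_1^\perp,S)$. It is injective
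on a suitable matrix subgroup of size $\lfloor d/2\rfloor$. Both
$I_0^\perp/I_1^\perp$ and $S$ are irreducible for $g$, so $g$ has at
most $Q^d$ fixed points in the image. Hence
$|R:C_R(g)|\ge Q^{\lfloor d/2\rfloor^2-d}$.

In both cases the elements of $R$ are $c_3$-bounded by Corollary
\ref{unip}, and Lemma \ref{normal} applies. \epf

The remaining elements need not normalize any nontrivial $p$-subgroup.
Suppose that $m=\dim E_g\ge n/200$. Let $L={\bf L}^F\le G$ be the simply
connected classical group of $E_g$, acting trivially on the other
primary components. It is normalized by $g$, and we put
$K=L\langle g\rangle$.

\begin{lemma}\label{values}
Let $\varepsilon>0$ and let $n$ be large in terms of $\varepsilon$. Then
$|\psi(g)|\le Q^{\varepsilon m^2}$ for every irreducible Brauer
character $\psi$ of $K$.
\end{lemma}

\pf Let $\bT$ be an $F$-stable maximal torus of $\bG$ containing $g_s$.
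It stabilizes the eigenspaces of $g_s$ and so normalizes ${\bf L}$. Thus
$\bH={\bf L}\bT$ is connected reductive with derived group ${\bf L}$.
The eigenvalues of $g_s$ on $E_g$ are distinct, so $g_s$ is regular in
$\bH$. Moreover $g_u$ centralizes $L$. Hence Corollary \ref{regcor}
applies, with $|W|\le2^mm!$.

Let $r$ be the number of primary components in $E_g$. We claim that the
type of $\bT$ in $\bH$ has a representative $w$ with $l(w)\le4mr$. The
weights of $\bT$ on $E_g\otimes\bar\F$ are $e_1,\ldots,e_m$ or
$\pm e_1,\ldots,\pm e_{m/2}$, and the roots of $\bH$ are of the form
$\pm e_i\pm e_j$. The map $F$ acts on the weights as $q\phi$, where
$\phi$ is a signed permutation with $r$ cycles. Number the $e_i$ such
that $\phi(e_i)=\pm e_{i+1}$ unless $i$ is the last index of its cycle.
Give $e_i$ the value $\pm i$, where the signs are chosen such that the
values of $e_i$ and $\phi(e_i)$ have the same sign unless $i$ is a last
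index. These values define a positive system. The sign of a root is that
of its term with the larger index. So $\phi$ can change the sign of a
root only if the root involves a last index. There are at most $4mr$
such roots, and the claim follows.

Thus $|\psi(g)|\le256^{mr}(2^mm!)^3$. The second factor is at most
$2^{\varepsilon m^2/2}$ for large $m$. If $Q^{\varepsilon/2}\ge256$, the
first is at most $Q^{\varepsilon m^2/2}$, since $r\le m$. Only finitely
many $Q$ remain. The components of $E_g$ belong to distinct polynomials,
so $r\le dQ^d+m/d$ for every integer $d\ge1$. Hence for these $Q$ the
ratio $r/m$ tends to zero as $m$ grows, and the same bound holds. \epf

This estimate is useful only for modules whose dimension is a fixed
power of $|G|$. We produce such modules by taking tensor powers.

\begin{lemma}\label{reg}
There is $c_5>0$ such that $g$ is $c_5$-bounded whenever
$\dim E_g\ge n/200$.
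\end{lemma}

\pf Let $N$ be a matrix subgroup of $L$ of size $a=\lfloor m/5\rfloor$.
Let $e$ be the least integer with $D^e\ge Q^{n^2/c_3}$ and put
$M=V^{\otimes e}$. The proportion of elements of $N$ whose matrix has
rank at most $a/4$ is at most $Q^{-a^2/2}$. The other elements $u$ have
support greater than $a/4$, so that
$|\varphi(u)/D|^{2e}\le Q^{-na/2}$ by Corollary \ref{unip}. Therefore
$$
\mu_M(N)\le2Q^{-a^2/2}.
$$
At most $Q^{a^2/4}$ characters $\zeta$ of $N$ have rank less than $a/8$.
By the Cauchy-Schwarz inequality
\begin{equation}\label{lowrank}
\sum_{\rk\zeta<a/8}\dim M_\zeta\le2Q^{-a^2/8}\dim M.
\end{equation}
The normalizer of $N$ in $L$ induces $SL_a(\F)$, acting by matrix
multiplication. So the orbit of a character of rank at least $a/8$ has
at least $Q^{(a-1)a/8}\ge Q^{a^2/10}$ elements. Hence the composition
factors of $M$ as a $kK$-module which have dimension less than
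$Q^{a^2/10}$ involve only characters of rank less than $a/8$. Their
total dimension is bounded by (\ref{lowrank}). For the other composition
factors Lemma \ref{values} gives
$|\psi(g)|\le Q^{a^2/20}\le Q^{-a^2/20}\psi(1)$. Adding up we obtain
$$
|\varphi(g)/D|^e\le2Q^{-a^2/8}+Q^{-a^2/20}\le Q^{-a^2/30}.
$$
Now $a\ge n/1100$ and $D^e\le Q^{n^2(1+1/c_3)}$. So the right hand side
is at most $D^{-c_5e}$ for a suitable $c_5>0$. \epf

Lemmas \ref{nonreg} and \ref{reg} together give:

\begin{thm}\label{classical}
There are absolute constants $n_0$ and $c_6>0$ with the following
property. Let $G$ be as in {\rm\ref{class}} with $n\ge n_0$, and let
$\ell\ne p$. Then
$$
|\varphi(g)|\le\varphi(1)^{1-c_6\supp(g)/n}
$$
for all irreducible Brauer characters $\varphi$ of $G$ and all
$\ell$-regular $g\in G$.
\end{thm}

\section{Finite groups of Lie type}

\begin{summ}\label{lie}{\rm
Let $\bG$ be a simple simply connected group in characteristic $p$ with
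a Steinberg endomorphism $F$, and let $G=\bG^F$. Let $\bB=\bT\bU$ be an
$F$-stable Borel subgroup, with $F$-stable maximal torus $\bT$ and
unipotent radical $\bU$, and put $B=\bB^F$. Let $W$ be the Weyl group
and $q$ the absolute value of the eigenvalues of $F$ on the characters
of $\bT$. We shall use the following results, for $q$ large.
\begin{enumerate}
\item Every nontrivial irreducible $kG$-module has dimension at least
$(q-1)/2$, \cite{lase}.
\item For irreducible $V$ the dimension of $H^1(G,V)$ is bounded in
terms of the rank, \cite{guti}.
\item The number of conjugates of a noncentral element needed to
generate $G$ is bounded in terms of the rank, \cite{gusa}.
\end{enumerate}}
\end{summ}

The reduction to unipotent elements in the next proof follows the
pattern of \cite{gl}. The first step is a finite analogue of the Mautner
phenomenon.

\begin{thm}\label{bounded}
For every $r$ there are $c>0$ and $q_0$ such that the following holds if
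$\bG$ has rank at most $r$ and $q\ge q_0$. For all $\ell\ne p$, all
nontrivial irreducible Brauer characters $\varphi$ and all noncentral
$\ell$-regular $g\in G$ we have $|\varphi(g)|\le q^{-c}\varphi(1)$.
\end{thm}

\pf We call a quantity \emph{small} if it is at most $Cq^{-c}$ for
positive constants $C,c$ depending only on $r$. Let $V$ afford $\varphi$
and let $D=\dim V$. We have to show that $|\varphi(g)|/D$ is small. For
$SL_2(q)$, ${}^2B_2(q^2)$ and ${}^2G_2(q^2)$ this is read off from the
character tables and the known decomposition matrices,
\cite{bo,bu,hi,lami}. We exclude these groups from now on.

(a) The centre $Z(\bU)$ is a product of root subgroups for dominant
roots, of which there are at most two. Take an $F$-orbit of the roots
which occur, and let $X$ be the group of $F$-fixed points in the product
of their root subgroups. These root subgroups and their opposites
generate a group whose $F$-fixed points form a subgroup $S$ isomorphic
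to $SL_2(q)$, or to ${}^2B_2(q^2)$ if $G={}^2F_4(q^2)$. We claim that
$\dim V^X/D$ is small.

Suppose that $V$ has $t$ trivial composition factors as a $kS$-module,
and let $Y_1,\ldots,Y_h$ be the others. Then $h/D$ is small by
\ref{lie}(i). Since the theorem holds for $S$, each ratio
$\dim Y_i^X/\dim Y_i$ is small. Since $S$ is perfect, the long exact
sequence gives $\dim V^S\ge t-\sum_i\dim H^1(S,Y_i)$. By \ref{lie}(ii)
it follows that $(\dim V^X-\dim V^S)/D$ is small.

For $x\in G$ let $d(x)$ be the codimension of $V^X\cap xV^X$ in $V^X$.
Then $d(xy)\le d(x)+d(y)$. Moreover $d$ vanishes on $B$, and $d/D$ is
small on $S$. A dominant root involves all simple roots, so $S$ lies in
no proper parabolic subgroup containing $B$. The sets $(BSB)^i$ are
unions of double cosets of $B$, and they increase until they form a
group. Hence $G=(BSB)^{|W|}$, and $d/D$ is small on $G$. By
\ref{lie}(iii) the intersection of a bounded number of translates
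$xV^X$ is $V^G=0$. This proves the claim.

(b) Let $1\ne u\in Z(\bU)^F$, and choose $X$ as in (a) such that the
component of $u$ in $X$ is nontrivial. There is a subgroup $T'$ of
$\bT^F$ which centralizes the other factor of $Z(\bU)^F$, if there is
one, and acts on $X$ as a subgroup of bounded index in the
multiplicative group of the underlying field. Indeed, if there is one
factor we take a torus of $S$. If there are two, then $G$ is split and
we take the image of a suitable cocharacter. If a character $\zeta$ of
$Z(\bU)^F$ is nontrivial on $X$, then the average of $\zeta$ over the
$T'$-conjugates of $u$ is small, by the usual estimate for Gauss sums.
Together with (a) this shows that $|\varphi(u)|/D$ is small.

(c) Let $\bR$ be the unipotent radical of a proper $F$-stable parabolic
subgroup containing $g$, and suppose that $g$ does not centralize $\bR$.
Then $C_{\bR}(g)$ is a proper closed subgroup of $\bR$. It is defined by
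equations of bounded degree, so its number of components is bounded. A
connected $F$-stable unipotent group of dimension $e$ has $q^e$ fixed
points. Hence the proportion of $x\in\bR^F$ with $[x,g]=1$ is small. By
Lemma \ref{comm}, $|\varphi(g)|/D$ is small provided the same is true
for all commutators $[x,g]\ne1$ with $x\in\bR^F$.

Taking $\bR=\bU$ and ascending the upper central series, we deduce from
(b) that the theorem holds for all unipotent elements. It then holds for
every $g$ in a proper parabolic subgroup, since an element which
centralizes $\bR$ lies in $Z(\bG)\bR$.

(d) If $g$ lies in no proper parabolic subgroup, then by the theorem of
Borel and Tits it centralizes no nontrivial unipotent element of $G$. So
$g$ is regular semisimple. By Theorem \ref{regular}, $|\varphi(g)|$ is
bounded in terms of $r$, and \ref{lie}(i) finishes the proof. \epf

\begin{notation}\label{sigma}{\rm
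Now let $G$ be any finite quasisimple group of Lie type in
characteristic $p$. If $G$ is a central quotient of a group in
\ref{class} with $n\ge n_0$, we put $\sigma(g)=\supp(g)/n$. Otherwise we
put $\sigma(g)=1$ for noncentral and $\sigma(g)=0$ for central $g$. For
noncentral $g$ we then have
\begin{equation}\label{count}
|g^G|\le|\{y\in G\mid\sigma(y)\le\sigma(g)\}|\le|G|^{9\sigma(g)}.
\end{equation}
Indeed, in the first case at most $Q^{3nd}$ elements have support at
most $d$, where $d\ge1$, and $|G|\ge Q^{n^2/3}$.}
\end{notation}

We can now prove the result announced in the introduction.

\begin{thm}\label{main}
There is an absolute constant $c_0$ with $0<c_0\le1$ such that the
following holds. Let $G$ be a finite quasisimple group of Lie type in
characteristic $p$, and let $\ell$ be zero or a prime different from
$p$. Then
$$
|\varphi(g)|\ \le\ \varphi(1)^{1-c_0\sigma(g)}\ \le\
\varphi(1)^{\,1-\frac{c_0}9\frac{\log|g^G|}{\log|G|}}
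$$
for every irreducible $\ell$-Brauer character $\varphi$ of $G$ and every
$\ell$-regular element $g\in G$.
\end{thm}

\pf The second inequality follows from (\ref{count}). For the first we
may assume that $\varphi$ is nontrivial and $g$ is noncentral. Then $g$
does not act as a scalar, so $|\varphi(g)|<\varphi(1)$. A given group
has only finitely many irreducible Brauer characters as $\ell$ varies.
We may therefore disregard finitely many groups and assume that $G$ is a
central quotient of a group as in \ref{lie}. We inflate $\varphi$ and
lift $g$ to an $\ell$-regular element. For classical groups with
$n\ge n_0$ we apply Theorem \ref{classical}. All other groups have
bounded rank, so $\varphi(1)$ is at most a fixed power of $q$, and we
apply Theorem \ref{bounded}. \epf

\begin{rem}{\rm
There is no such bound in the describing characteristic. The Brauer
character of the natural module of $SL_2(p)$ takes the value
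$2\cos(2\pi/(p-1))$.}
\end{rem}

The Hecke algebras of \cite{digr} act on homomorphisms from
Harish-Chandra induced modules, so they see a module through its
Harish-Chandra restrictions. Our first application bounds the size of
these.

\begin{cor}\label{fixed}
Let $G$ be a finite simple group of Lie type, let $\ell\ne p$, and let
$V$ be an irreducible $kG$-module of dimension $D$. For every subgroup
$A$ of order prime to $\ell$ we have
$$
\dim V^A\le2\,D^{\,1-\frac{c_0}{18}\frac{\log|A|}{\log|G|}}.
$$
In particular this bounds the dimension of a Harish-Chandra restriction
of $V$, taking for $A$ the corresponding unipotent radical.
\end{cor}

\pf Define $x$ by $|A|=|G|^{18x}$. By (\ref{count}) at most $|A|^{1/2}$
elements $g$ satisfy $\sigma(g)\le x$. Averaging the Brauer character
over $A$ we get
$\dim V^A/D\le|G|^{-9x}+D^{-c_0x}\le2D^{-c_0x}$. \epf

Liebeck, Shalev and Tiep \cite{lst} conjectured a bound for the
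diameters of the McKay graphs of simple groups. For groups of Lie type
it was proved in \cite{lati}. The following is its modular counterpart.

\begin{cor}\label{tensor}
Let $G$ be a finite simple group of Lie type, let $\ell\ne p$, and let
$V$ be an irreducible $kG$-module of dimension $D$. Let $e$ be an
integer with $D^e\ge|G|^{27/c_0}$. Then every irreducible $kG$-module
$Y$ is a composition factor of $V^{\otimes e}$. More precisely, if
$P(Y)$ is the projective cover of $Y$, then
$$
\frac34\ \le\ \frac{[V^{\otimes e}:Y]\,|G|}{D^e\dim P(Y)}\ \le\ \frac54.
$$
\end{cor}

\pf Let $\varphi$ and $\Phi$ be the Brauer characters of $V$ and $P(Y)$.
List the $\ell$-regular elements $g_1=1,g_2,\ldots$ in order of
increasing $\sigma$. Then
$$
[V^{\otimes e}:Y]=\frac1{|G|}\sum_i\varphi(g_i)^e\,\Phi(g_i^{-1}).
$$
By Theorem \ref{main} and (\ref{count}) we have
$|\varphi(g_i)/D|^e\le|G|^{-27\sigma(g_i)}\le i^{-3}$. The assertion
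follows, since $|\Phi(g_i^{-1})|\le\Phi(1)$ and
$\sum_{i\ge2}i^{-3}<1/4$. \epf

Finally we record what section two says about decomposition matrices.

\begin{cor}\label{decomp}
There is an absolute constant $C$ such that the following holds. Let $G$
be a finite simply connected group of Lie type as in {\rm\ref{lie}} and
let $\ell\ne p$. Then for every irreducible Brauer character $\varphi$
of degree greater than one there is an ordinary irreducible character
$\chi$ with $d_{\chi\varphi}\ne0$ and $\chi(1)\le\varphi(1)^C$.
\end{cor}

\pf If Theorem \ref{lift} applies, then
$\Psi(1)\le Q^{nJ}\le\varphi(1)^{60}$, and we take a suitable
constituent of $\Psi$. Otherwise either $\tau>n/40$ or the rank is
bounded. In both cases $|G|$ itself is at most a fixed power of
$\varphi(1)$, in the second by \ref{lie}(i). \epf

\begin{thebibliography}{99}\footnotesize

\bibitem{blst} R.~Bezrukavnikov, M.~W. Liebeck, A.~Shalev and
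P.~H. Tiep, Character bounds for finite groups of Lie type,
\emph{Acta Math.} 221 (2018), 1--57.

\bibitem{bo} C.~Bonnaf\'e, \emph{Representations of $SL_2(\F_q)$},
Springer, 2011.

\bibitem{brmi} M.~Brou\'e and J.~Michel, Blocs et s\'eries de Lusztig
dans un groupe r\'eductif fini, \emph{J. Reine Angew. Math.} 395 (1989),
56--67.

\bibitem{bdt} O.~Brunat, O.~Dudas and J.~Taylor, Unitriangular shape of
decomposition matrices of unipotent blocks, \emph{Ann. of Math.} 192
(2020), 583--663.

\bibitem{bu} R.~Burkhardt, \"Uber die Zerlegungszahlen der
Suzukigruppen $Sz(q)$, \emph{J. Algebra} 59 (1979), 421--433.

\bibitem{dl} P.~Deligne and G.~Lusztig, Representations of reductive
groups over finite fields, \emph{Ann. of Math.} 103 (1976), 103--161.

\bibitem{digr} R.~Dipper and J.~Gruber, Generalized $q$-Schur algebras
and modular representation theory of finite groups with split
$(BN)$-pairs, arXiv:math/9808096.

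\bibitem{dija} R.~Dipper and G.~James, The $q$-Schur algebra,
\emph{Proc. London Math. Soc.} 59 (1989), 23--50.

\bibitem{et1} A.~Eteve, Tilting representations of finite groups of Lie
type, arXiv:2412.13326.

\bibitem{et2} A.~Eteve, Generic unipotent representations of finite
reductive groups, arXiv:2611.16014.

\bibitem{et3} A.~Eteve, On the Brou\'e--Digne--Michel conjectures:
disjointness of the cohomology groups, arXiv:2611.16017.

\bibitem{ge} P.~G\'erardin, Weil representations associated to finite
fields, \emph{J. Algebra} 46 (1977), 54--101.

\bibitem{grs} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{The descent
map from automorphic representations of $GL(n)$ to classical groups},
World Scientific, 2011.

\bibitem{gl} D.~Gluck, Sharper character value estimates for groups of
Lie type, \emph{J. Algebra} 174 (1995), 229--266.

\bibitem{glma} D.~Gluck and K.~Magaard, Cross-characteristic character
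and fixed point space ratios for groups of Lie type, \emph{J. Algebra}
204 (1998), 188--201.

\bibitem{grhi} J.~Gruber and G.~Hiss, Decomposition numbers of finite
classical groups for linear primes, \emph{J. Reine Angew. Math.} 485
(1997), 55--91.

\bibitem{glt1} R.~M. Guralnick, M.~Larsen and P.~H. Tiep, Character
levels and character bounds, \emph{Forum Math. Pi} 8 (2020), e2.

\bibitem{glt2} R.~M. Guralnick, M.~Larsen and P.~H. Tiep, Character
levels and character bounds for finite classical groups,
\emph{Invent. Math.} 235 (2024), 151--210.

\bibitem{gmst} R.~M. Guralnick, K.~Magaard, J.~Saxl and P.~H. Tiep,
Cross characteristic representations of symplectic and unitary groups,
\emph{J. Algebra} 257 (2002), 291--347.

\bibitem{gusa} R.~M. Guralnick and J.~Saxl, Generation of finite almost
simple groups by conjugates, \emph{J. Algebra} 268 (2003), 519--571.

\bibitem{guti} R.~M. Guralnick and P.~H. Tiep, First cohomology groups
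of Chevalley groups in cross characteristic, \emph{Ann. of Math.} 174
(2011), 543--559.

\bibitem{guho} S.~Gurevich and R.~Howe, Small representations of finite
classical groups, in: \emph{Representation theory, number theory, and
invariant theory}, Progr. Math. 323, Birkh\"auser, 2017, 209--234.

\bibitem{hi} G.~Hiss, The Brauer trees of the Ree groups,
\emph{Comm. Algebra} 19 (1991), 871--888.

\bibitem{lase} V.~Landazuri and G.~M. Seitz, On the minimal degrees of
projective representations of the finite Chevalley groups,
\emph{J. Algebra} 32 (1974), 418--443.

\bibitem{lami} P.~Landrock and G.~O. Michler, Principal 2-blocks of the
simple groups of Ree type, \emph{Trans. Amer. Math. Soc.} 260 (1980),
83--111.

\bibitem{lati} M.~Larsen and P.~H. Tiep, Uniform character bounds for
finite classical groups, \emph{Ann. of Math.} 200 (2024), 1--70.

\bibitem{lst} M.~W. Liebeck, A.~Shalev and P.~H. Tiep, On the diameters
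of McKay graphs for finite simple groups, \emph{Israel J. Math.} 241
(2021), 449--464.

\bibitem{spst} T.~A. Springer and R.~Steinberg, Conjugacy classes, in:
\emph{Seminar on algebraic groups and related finite groups}, Lecture
Notes in Math. 131, Springer, 1970, 167--266.

\bibitem{zhu} X.~Zhu, Tame categorical local Langlands correspondence,
preprint, 2025.

\end{thebibliography}

\end{document}
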